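\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\subs}{\subseteq}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\numberwithin{equation}{section}

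\begin{document}
\title{A multidimensional Szemer\'edi theorem in products of arbitrary sparse sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any set of positive integers with at least $N/(\log N)^K$ elements up to $N$, for some $K$ and all large $N$. We prove that every subset of $X^d$ of positive relative upper density contains affine copies of every finite set $F\subs\Z^d$. No pseudo-randomness of $X$ is assumed. In particular, the multidimensional Szemer\'edi theorem in the primes holds for reasons of density alone.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background.}
Green and Tao \cite{GT1} proved that relatively dense sets of primes contain long arithmetic progressions, and Furstenberg and Katznelson \cite{FK} proved that dense subsets of $\Z^d$ contain constellations of every shape. The common extension, to dense sets of $d$-tuples of primes, is due to Cook, Magyar and Titichetrakun \cite{CMT} and to Tao and Ziegler \cite{TZ}. Fox and Zhao \cite{FZ} gave a third proof. These proofs differ in how much they need to know about the primes. Those of \cite{TZ,FZ} use asymptotics for linear equations in primes, while the point of \cite{CMT} is that the linear forms condition for a sieve weight is enough.

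In one dimension no arithmetic information is needed at all. The recent preprint \cite{OAI}, building on \cite{KM,LSS1}, shows that subsets of $[N]$ of density $\exp(-(\log N)^{c_k})$ contain $k$-term progressions, which settles Erd\H{o}s's conjecture on divergent reciprocal sums. That theorem does not seem to imply the corresponding statement in higher dimensions. It produces many constellations in $X^d$, but they might all be concentrated on a small part of $X^d$, which a dense subset can avoid. Nor can one forget the product structure, since the known bounds for general patterns in $[N]^d$ are far too weak.

Here we show that in every dimension the only property of the primes that matters is their number.

\subsection{Main results.}
Write $X_N=X\cap[N]$. The relative upper and lower densities of $A\subs X^d$ are the upper and lower limits of $|A\cap X_N^d|/|X_N|^d$. A non-trivial affine copy of $F$ is a set $x+tF$ with $x\in\Z^d$ and $t\in\N$.

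\begin{thm}\label{T1}
Let $X\subs\N$ and $A\subs X^d$, and assume one of the following.
\begin{enumerate}
\item $|X_N|\ge N(\log N)^{-K}$ for some $K$ and all large $N$, and $A$ has positive relative upper density.
\item $\sum_{x\in X}1/x=\infty$, and $A$ has positive relative lower density.
\end{enumerate}
Then $A$ contains infinitely many non-trivial affine copies of every finite $F\subs\Z^d$.
\end{thm}

With Chebyshev's bound this gives the theorem of \cite{CMT,TZ}. It applies equally to the Chen primes, to the values of Euler's function, and to any set of primes of relative density $(\log N)^{-K}$. The finite version is as follows.

\begin{thm}\label{T2}
For every $\delta>0$ and finite $F\subs\Z^d$ there is $\theta>0$ such that the following holds for large $N$. If $X_1,\dots,X_d\subs[N]$ satisfy
\begin{equation}\label{dens}
|X_i|\ge N\exp\big(-(\log\log N)^{1+\theta}\big),
\end{equation}
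then every $A\subs X_1\times\dots\times X_d$ with $|A|\ge\delta\prod_i|X_i|$ contains a non-trivial affine copy of $F$.
\end{thm}

Some lower bound on $|X_i|$ is necessary, by Behrend's construction \cite{Be}. One expects the theorem to hold down to density $\exp(-(\log N)^c)$. We do not prove that, and for $d=1$ our result is weaker than \cite{OAI}.

An \emph{$\ell$-grid} is a set $\prod_{i\le d}\{x_i+r,\dots,x_i+\ell r\}$ with $r\neq0$. As in \cite{FZ}, it suffices to find a grid on which $A$ is dense.

\begin{thm}\label{T3}
For all $d,\ell\ge1$ and $\si>0$ there is $\theta>0$ such that the following holds for large $N$. If the $X_i$ satisfy \eqref{dens} and $\vp:\prod_iX_i\to[-1,1]$ has mean at least $\si$, then $\vp$ has positive mean on some $\ell$-grid contained in $\prod_iX_i$.
\end{thm}

\begin{proof}[Proof that Theorem \ref{T3} implies Theorems \ref{T2} and \ref{T1}]
By \cite{FK}, choose $\ell$ so that all subsets of $[\ell]^d$ of density at least $\delta/2$ contain a copy of $F$, and take $\vp=\1_A-\delta/2$. This gives Theorem \ref{T2}. In case (2) of Theorem \ref{T1} one has $|X_N|\ge N(\log N)^{-2}$ infinitely often. So in both cases Theorem \ref{T2} applies for infinitely many $N$, even after finitely many points are deleted from $A$.
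\end{proof}

\subsection{Nilsequences and certificates.}
The integers $d,s\ge1$ are fixed, $n=6(s+1)$, and $e(x)=e^{2\pi ix}$. Most statements involve a large parameter $Q$. A quantity is \emph{moderate} if it is at most $\exp(Q^{O(1)})$, and \emph{substantial} if it is at least $\exp(-Q^{O(1)})$. The exponents may increase a bounded number of times in a proof. An error is \emph{negligible} if a moderate choice of the later parameters makes it smaller than any substantial quantity fixed earlier. A length is \emph{long} if it is at least $\exp(Q^C)$, where $C$ is large in terms of the exponents in the proof at hand. Those exponents do not depend on $C$.

A \emph{box} is a set $\Om=\prod_{i\le m}[N_i]$ with $m\le Q^{O(1)}$. It is long if all its sides are. A \emph{cube} is a box $[M]^n$. A \emph{slice} of $\Om$ is the intersection of a translated sub-box with a coset of $q\Z^m$, and we identify it with a box by rescaling. It has complexity $Q$ if $q\le e^Q$ and its density is at least $e^{-Q}$.

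We use the terminology of \cite{GT3,LSS1} for filtered nilmanifolds $G/\Ga$, with $G_0=G_1=G$. Thus $g$ is a polynomial sequence if $\log g(t)=\sum_\nu X_\nu t^\nu$ with $X_\nu\in\log G_{|\nu|}$. A nilsequence $\Phi(g(t)\Ga)$ has complexity $Q$ if $\dim G\le Q$, and the height of the Mal'cev basis and the Lipschitz norm of $\Phi$ are at most $e^Q$.

Unless stated otherwise, slices and nilsequences have complexity $Q^{O(1)}$, subgroups are connected, subgroups and homomorphisms are rational of moderate height, and sublattices have moderate index. Up to negligible rounding there are only moderately many choices for all these data apart from $g$ and $\Phi$. They can therefore be fixed by the pigeonhole principle.

\begin{defin}
Let $H\le G$. Let $\phi:G/H\to[0,\infty)$ be moderately Lipschitz and supported in the image of a ball of moderate radius. The function
\[\Phi(x\Ga)=\sum_{\ga\in\Ga/(\Ga\cap H)}\phi(x\ga H)\]
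is an \emph{$H$-series}, of \emph{rank} $\dim G/H$. A \emph{certificate} for $u:\Om\to\R$ consists of a slice $S$, a series $\Phi$ on a nilmanifold of degree at most $s$, and a polynomial sequence $g$, whose \emph{score} $\E_{t\in S}\,u(t)\Phi(g(t)\Ga)$ is positive. It has complexity $Q$ if the score is at least $e^{-Q}$, $\dim G\le Q$, and all the moderate bounds involved are at most $e^Q$.
\end{defin}

Every non-negative Lipschitz function is a series with $H$ trivial. A certificate for $f-\la$ says that $f$ has density above $\la$ on a structured set. The cost of passing from that set to a progression is governed by the rank, which may be far smaller than the complexity.

\subsection{A lifting theorem and a counting lemma.}
A \emph{product sub-cube} of $\Om^d$ is a set $V_1\times\dots\times V_d$, where the $V_i\subs\Om$ are images of one cube under injective integer affine maps with the same linear part. A \emph{marginal} of $U:\Om^d\to\R$ is obtained by averaging over all but one of the $d$ variables.

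\begin{thm}[Lifting theorem]\label{T4}
There is $C=C(d,s)$ with the following property. Let $\Om$ be a cube of side at least $\exp(Q^C)$, and let $U:\Om^d\to[-3,3]$, $f_i:\Om\to[0,1]$ and $\la_i\ge0$. Assume that
\begin{enumerate}
\item[(a)] some marginal of $U$ has a certificate of rank at most $c$ and complexity $Q$;
\item[(b)] whenever $U$ has positive mean on a product sub-cube $\prod_i V_i$ of side at least $e^Q$, some $f_i-\la_i$ has a certificate on $V_i$ of rank at most $c'$ and complexity $Q$.
\end{enumerate}
Then some $f_i-(1-1/Q)\la_i$ has a certificate on $\Om$ of rank at most $c'+sc$ and complexity $Q^C$.
\end{thm}

\begin{prop}[Counting lemma]\label{count}
Fix a small $\eps>0$ and distinct integer linear forms $l_1,\dots,l_t$ in two variables, with $t\le s$. There is $C$ with the following property. Let $M$ be long and coprime to $C!$, and identify $[M]^n$ with $\Z_M^n$. Let $w:[M]^n\to[0,1]$ have mean at least $e^{-Q}$, and suppose that $w-(1+\eps)\E w$ has no certificate of complexity $Q^C$. Put $\nu=w/\E w$. Then for every probability density $\rho\le e^Q$ on $(\Z_M^n)^2$,
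\[\E_{x,r,r'}\,\rho(r,r')\prod_{i\le t}\nu(x+l_i(r,r'))=1+O(\eps^{2^{-t}}).\]
\end{prop}

The strategy behind these two statements is that of \cite{OAI}. Shift comparison, counting from upper bounds alone, and lifting with additive rank by means of constrained affine paths, rank cuts and top-degree symbols all originate there. The increment theorem of \cite{OAI} concerns a single progression-free function, whereas our $d$ sets contain many progressions. We therefore prove the versions we need, and quote no result from \cite{OAI}. The new elements are the simultaneous form of the lifting theorem and the argument of Section 5.

\subsection{Sketch of the proof.}
Suppose that $\vp$ violates Theorem \ref{T3} and that $\prod_i X_i$ has density $e^{-p}$. If a suitable weight on $X_1$ has no density increment, then by the counting lemma every moderately large set of common differences covers that weight evenly with progressions. This reduces the problem to $d-1$ sets. It follows that some $X_i$ gains any prescribed constant factor $L$, with a certificate of rank $p^{O(1)}$.

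Passing to a progression now would divide $\log N$ by $p^{O(1)}$. Doing so $p$ times is too expensive even for the primes. Instead we use the lifting theorem to combine $4d$ increments into one. This squares $L$, multiplies the rank by a constant, and raises the complexity to a constant power. After a small multiple of $\log p$ rounds the gain is $\exp(p^\tau)$, for some $\tau>0$, while the rank is still $p^{O(1)}$. Only $O(p^{1-\tau})$ passages to progressions are then needed.

\subsection{Outline of the paper.}
Section 2 collects facts about nilsequences and their restrictions to random cubes. Section 3 proves Theorem \ref{T4}, Section 4 proves Proposition \ref{count}, and Section 5 proves Theorem \ref{T3}. The appendix contains the degree one case of shift comparison. We write $\Delta_hu(x)=u(x+h)\overline{u(x)}$, and $\|u\|_{U^k}$ for the Gowers norm. Functions on a box are extended by zero.

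\section{Basic properties of nilsequences and their restrictions}

\subsection{Factorizations.}
A polynomial on $\prod_i[N_i]$ is \emph{slow} if its coefficient of $t^\nu$ is at most a moderate multiple of $\prod_i N_i^{-\nu_i}$. It is \emph{rational} if its coefficients have a moderate common denominator, and \emph{major} if it is slow plus rational. These properties survive integer affine maps from one box into another. On long boxes they pass from a slice to the whole box.

A polynomial sequence is slow or rational if its logarithm is. We say that $g$ \emph{factors through} $L\le G$ if $g=ag'\ga$, where $a$ is slow, $\ga$ is rational and $g'$ takes values in $L$.

We use the following standard facts. See \cite[Appendix A]{GT3} and, for the dependence on the dimension, the appendices of \cite{Le,LSS1}.

\smallskip
(F1) Subgroups, quotients, sublattices and products of $Q^{O(1)}$ factors give nilmanifolds of complexity $Q^{O(1)}$. The natural maps between them are moderately Lipschitz, and so are the inverses of the natural embeddings.

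(F2) Given a moderate denominator, every lattice has a sublattice $\Ga'$ normalized by all elements with that denominator. Rational sequences are periodic modulo $\Ga'$ with moderate period. So if $g=ag'\ga$, the box splits into slices on which $g(t)\Ga$ is negligibly far from $a_0g'(t)\ga_0\Ga$, with $a_0,\ga_0$ of moderate size and $\ga_0$ rational. We call this \emph{freezing} $a$ and $\ga$.

(F3) If $\chi:G\to\R^c$ is a homomorphism and $\chi\circ g$ is major, then $g$ factors through $\ker\chi$. Factorizations in a quotient of $G$ lift to $G$. Both statements follow by lifting coefficients along rational linear sections.

(F4) In a nilmanifold of degree $k$, one vertex of a $(k+1)$-dimensional cube is a function of the others \cite[Proposition 11.5]{GT2}. This function is moderately Lipschitz by (F1). A partition of unity and Cauchy--Schwarz then give the following. If $|u|\le1$ and $u$ correlates substantially with a nilsequence of degree $k\ge1$ on a slice, then $\|u\|_{U^{k+1}}$ is substantial. So is the box norm of $u$, for any partition of the variables into $k+1$ blocks.

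\begin{thmA}[{\cite[Theorem 1.2]{LSS1}}]
If $|u|\le1$ on a box and $\|u\|_{U^{k+1}}$ is substantial, then $u$ correlates substantially with a nilsequence of degree $k$ and complexity $Q^{O(1)}$.
\end{thmA}

The version for boxes follows from the one for intervals by the Freiman embedding $t\mapsto\sum_it_i\prod_{j<i}4N_j$. Write $G_{(k)}$ for the lower central series.

\begin{thmB}[\cite{Le}; see also {\cite[Theorem 5.4]{LSS1}}]
Let $G_{(k+1)}$ be trivial and let $\Phi$ have a vertical frequency $\zeta$ on $G_{(k)}$, of moderate height. Suppose that the nilsequence $\Phi(g(t)\Ga)$ has substantial mean on a long cube. Then there is a homomorphism $\chi:G\to\R^c$ such that $\chi\circ g$ is major and $\zeta$ vanishes on $(\ker\chi)_{(k)}$.
\end{thmB}

We also need Weyl's inequality. Suppose that $|\E\,e(P)|\ge\delta$ on a box with sides $N_i\ge\delta^{-O(1)}$. Then each top-degree coefficient $a_\nu$ of $P$ satisfies $\|qa_\nu\|\le\delta^{-O(1)}\prod_i N_i^{-\nu_i}$ for some $1\le q\le\delta^{-O(1)}$. The constants depend only on the degree, since the variables not occurring in $t^\nu$ can be fixed.

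\begin{lemma}\label{weyl}
If $e(P)$ has substantial mean on a slice of a long box, then $P$ is major.
\end{lemma}
\begin{proof}
The top-degree part is major by Weyl's inequality. Pass to a slice on which that part is almost constant modulo $1$ and the mean is still substantial, and induct on the degree.
\end{proof}

\begin{lemma}\label{series}
Let $\Phi$ be an $H$-series.
\begin{enumerate}
\item Let $L\le G$, and let $a_0,\ga_0$ be as in \emph{(F2)}. Let $\Ga_L$ be a sublattice of $L\cap\ga_0\Ga\ga_0^{-1}$. Then $x\mapsto\Phi(a_0x\ga_0\Ga)$ is a sum of moderately many series on $L/\Ga_L$, for subgroups $L\cap\ga H\ga^{-1}$.
\item The average of $\Phi$ over a central subgroup $Z$ is an $HZ$-series.
\end{enumerate}
Neither operation increases the rank.
\end{lemma}
\begin{proof}
For (1), split $\ga_0\Ga H/H$ into $\Ga_L$-orbits. The orbit of $\ga H$ contributes the series with kernel $x\mapsto\phi(a_0x\ga H)$. If this kernel is non-zero, reduction modulo $\Ga_L$ and $\Ga\cap H$ shows that $\ga$ can be taken of moderate size.

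It remains to bound the support of the kernel. Let $x\in L$ satisfy $x=by$, with $y\in H'=\ga H\ga^{-1}$ and $b\in G_k$ of moderate size. Then $\log b\equiv\log x-\log y$ modulo $\log G_{k+1}$. By linear algebra $\log b\equiv X-Y$ for some $X\in\log L$ and $Y\in\log H'$ of moderate size. Replacing $x,y$ by $e^{-X}x,e^{-Y}y$ moves $b$ into $G_{k+1}$. Iterating from $k=1$, we see that $x$ is within moderate distance of $L\cap H'$.

For (2), the new kernel is a multiple of the integral of $\phi$ over $HZ/H$.
\end{proof}

The next lemma is a standard use of the Hahn--Banach theorem; compare \cite{Go}.

\begin{lemma}\label{model}
Let $\|\cdot\|_*\le\|\cdot\|_{L^1}$ be a seminorm on the functions on a finite set, and let $\Psi$ be a set of $1$-bounded functions. Suppose that every $1$-bounded $u$ with $\|u\|_*\ge\tau^2$ has correlation at least $\delta$ with a member of $\Psi$. Then every $1$-bounded $u$ is within $2\tau$, in $\|\cdot\|_*$, of a combination of $O((\delta\tau)^{-2})$ members of $\Psi$ whose coefficients have absolute sum at most $1/\delta$.
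\end{lemma}
\begin{proof}
Suppose that no combination with this coefficient sum is within $\tau$ of $u$. Then some $D$ in the dual unit ball has $|\langle u,D\rangle|\ge\tau+\delta^{-1}\sup_{\psi\in\Psi}|\langle\psi,D\rangle|$. But $|D|\le1$ and $\|D\|_*\ge\|D\|_2^2\ge\tau^2$, so the right side exceeds $1$, a contradiction. Random sampling reduces the number of terms, with an $L^2$ error at most $\tau$.
\end{proof}

\subsection{Random cubes.}
Let $M$ be long, let $\kappa<1$ be substantial, and let $\Om=\prod_i[N_i]$ with $N_i\ge M^{2n}$. A \emph{plain} matrix is a random $m\times n$ matrix $v$ whose entries $v_{ia}$ are independent and uniform on $[\kappa N_i/M]$. A random matrix with entries in these ranges is \emph{nearly plain} if its Fourier transform is everywhere within $1/M$ of that of the plain matrix. It is then equidistributed among slices of its range, up to negligible errors.

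In either case put $V(t)=x+vt$, where $x$ is independent of $v$ and uniform on $\Om$. For plain $v$, the map $V$ injects $[M]^n$ into $\Om$ outside an event of probability $O(m\kappa+1/M)$.

\begin{lemma}\label{minor}
Let $v$ be nearly plain, $S$ a slice of $[M]^n$, and $\delta$ substantial. There is a moderate $R$ such that for all $u$,
\[\E_V\big|\E_{t\in S}u(V(t))\big|^2\le\delta\|u\|_2^2+R^{O(m)}\max_\xi\big|\E_{y\in\Om}u(y)e(-\xi\cdot y)\big|^2,\]
where $\xi=a/q+\beta$ with $q\le R$ and $|\beta_i|\le R/N_i$.
\end{lemma}
\begin{proof}
Apply Plancherel's theorem in $x$. The multiplier is $\E_v\E_{t,t'\in S}\,e(\xi\cdot v(t-t'))$, and it changes by at most $1/M$ if $v$ is made plain. If it exceeds $\delta$, Lemma \ref{weyl} in the variables $v,t,t'$ shows that $\xi$ has the stated form. Such $\xi$ have measure at most $R^{O(m)}/|\Om|$.
\end{proof}

\begin{lemma}\label{zero}
Let $v$ be nearly plain and $S$ a slice of $[M]^n$. Consider a substantial set of maps $V$ with $V(S)\subs\Om$.
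\begin{enumerate}
\item If $P\circ V$ is major on $S$ for all these $V$, then $P$ is major.
\item Suppose that for all these $V$ we have a factorization $g\circ V=a_Vg_V\ga_V$ through $L$ on $S$. Then $g$ has a factorization $ag'\ga$ through $L$ such that, for a substantial set of these $V$, one has $g_V=a'_V\,(g'\circ V)\,\ga'_V$ with $a'_V$ slow and $\ga'_V$ rational in $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The function $e(P\circ V)$ is almost constant on a smaller slice, which we may take independent of $V$. Apply Lemma \ref{minor} and then Lemma \ref{weyl}.

(2) Each $LG_{k+1}$ is normal in $LG_k$, with abelian quotient. So it suffices to move all the sequences from $G$ into $\ker\chi$, where $\chi:G\to\R^c$ is onto and vanishes on $L$. By (1), $\chi\circ g$ is major, so $g=ag'\ga$ with $g'$ in $\ker\chi$. Then $g_V=a'_V(g'\circ V)\ga'_V$ with $\chi a'_V+\chi\ga'_V=0$. A polynomial on a long box that is both slow and rational is a constant of moderate height. So we may assume that $\chi\ga_V'=\chi(\ga_0)$ for a fixed rational $\ga_0$. Now replace $g'$ by $\ga_0^{-1}g'\ga_0$.
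\end{proof}

\subsection{Relative equidistribution.}
Theorem B holds on every long box. Indeed, the mean is substantial on a substantial set of plain random cubes, we may fix $\chi$, and Lemma \ref{zero}(1) applies.

\begin{lemma}\label{central}
Let $Z\le G$ be central and let $g$ be a polynomial sequence on a long box. For $i\le Q^{O(1)}$, suppose that $\Phi_i$ has frequency $\xi_i$ on $Z$, and that the nilsequence $\Phi_i(g\Ga)$ has substantial mean on some slice $S_i$. Then $g$ factors through a subgroup $L$ such that every $\xi_i$ vanishes on $L\cap Z$.
\end{lemma}
\begin{proof}
We induct on the least $k$ such that all $\Phi_i$ are $G_{(k+1)}$-invariant. If $k=0$ they are non-zero constants, so $\xi_i=0$.

Otherwise, by Fourier approximation, replace each $\Phi_i$ by a component with a frequency $\zeta_i$ on $G_{(k)}/G_{(k+1)}$ whose mean is still substantial. Apply Theorem B in $G/G_{(k+1)}$ on each $S_i$. By (F3) we get $g=ag'\ga$ on the whole box, where $g'$ lies in the common kernel $G'$ of the resulting homomorphisms. Freezing $a,\ga$ on a suitable part of $S_i$ gives a function $x\mapsto\Phi_i(a_ix\ga_i\Ga)$ with substantial mean along $g'$. These functions are defined modulo a common sublattice of $G'$. They have frequency $\xi_i$ on $G'\cap Z$, and they are $G'_{(k)}$-invariant. So the induction hypothesis applies.
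\end{proof}

The device of choosing a basis among the significant frequencies, used in the next proof, comes from the sunflower arguments of \cite{GTZ,LSS1}.

\begin{lemma}\label{rel}
Let $B=\Phi(g_0\Ga^0)$ be a nilsequence on a long box, and let $\Psi$ be any set of nilsequences, all of complexity $Q$. There are $r\le Q^{O(1)}$ members of $\Psi$, with polynomial sequences $g_1,\dots,g_r$, and a function $\bar B$, with the following properties.
\begin{enumerate}
\item $\bar B$ is an average of functions $\Phi(\tilde g\Ga^0)$ with $\tilde g$ polynomial.
\item $|\E(B-\bar B)\psi|\le e^{-Q}$ for every $\psi\in\Psi$.
\item On each residue class to a moderate modulus, $\bar B(t)$ is a moderately Lipschitz function of $(t_j/N_j)_j$ and of the points $g_i(t)\Ga'_i$, $1\le i\le r$, for suitable sublattices $\Ga_i'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G^0$ be the group of $B$. For $k=s+1,s,\dots,1$ we construct members of $\Psi$ and a factorization $(g_0,g_1,\dots)=ag'\ga$ through a subgroup $W$ of the product group. Put $N_k=W\cap G^0_k$ and
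\[B_k(t)=\int\Phi\big(a_0(t)g'_0(t)\,z\,\ga_0(t)\Ga^0\big)\,dz.\]
Here the subscript $0$ denotes the $G^0$-component, and $z$ runs over $N_k$ modulo a sublattice as in (F2). We require $B-B_k$ to have negligible correlation with all of $\Psi$. For $k=s+1$ take $W=G^0$.

Suppose this is done for $k+1$. The group $Z=N_k/N_{k+1}$ is central in $W/N_{k+1}$. Using a Fej\'er kernel on $Z$, approximate $B_{k+1}$ by moderately many components with a frequency on $Z$. Call a frequency significant if its component has correlation at least $\tau$ with some member of $\Psi$, where $\tau$ is a small substantial number. Let $Z_0$ be the common kernel of the significant frequencies. Averaging over $Z_0$ removes only insignificant components, so it changes all correlations with $\Psi$ negligibly.

Choose a basis among the significant frequencies. For each, adjoin a correlating member of $\Psi$ and freeze $a,\ga$ on a suitable slice. Lemma \ref{central} gives a further factorization, through a subgroup $W'$ with $W'\cap Z\subs Z_0$. Take the preimage of $W'Z_0$ as the new $W$. The new $N_k$ is the preimage of $Z_0$. Since this is normal in the old $W$, the new $B_k$ is exactly the average just formed.

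Put $\bar B=B_1$. Properties (1) and (2) are clear. The group $W/N_1$ embeds in the product of the adjoined groups, so (3) follows from (F1) and (F2).
\end{proof}

\section{Lifting of certificates}

\subsection{Averages over random cubes.}
A cube in a box of high dimension misses most residue classes modulo every prime. The next lemma shows that only a few primes matter.

\begin{lemma}\label{primes}
Let $v$ be nearly plain, $S$ a slice of $[M]^n$, and $\eta=e^{-Q}$. Let $f,B:\Om\to[0,1]$, where $B$ is a nilsequence. Suppose that
\begin{equation}\label{gain}
\E_{t\in S}\big(f-(1+1/Q)B\big)(V(t))\ge\eta
\end{equation}
with probability at least $\eta$. Then $f-B$ has mean at least $\eta/10$ on some slice of $\Om$.
\end{lemma}
\begin{proof}
Let $t_0+q_0\Z^n$ be the coset defining $S$, and let $\cV$ be its image under $V$. Choose a large moderate $R$. Partition $\Om$ into moderately many small sub-boxes $I$, and then partition the range of $(x,v)$ into much smaller sub-boxes $z$. Up to negligible errors and exceptions, the proportion of $t\in S$ with $V(t)\in I$ is a number $\pi_z(I)$ depending only on $z$. This remains so when $t$ is confined to a residue class of moderate modulus. For bounded $u$ put
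\[\hat u_z(\xi)=\sum_I\pi_z(I)\,\E_{y\in I}u(y)e(-\xi\cdot y),\qquad H_qu=\sum_{\xi\text{ of order }q}\hat u_z(\xi)\,\E_{y\in\cV}\,e(\xi\cdot y).\]
A character of order $q$ is constant on $\cV$ with probability $O((q_0/q)^n)$. Orthogonality in $x$ and Bessel's inequality therefore give, for moderate $q$,
\begin{equation}\label{decay}
\E|H_qu|\ll q_0^{n}q^{-4}.
\end{equation}
Moreover $\E_{t\in S}u(V(t))-\sum_{q\le R}H_qu$ is negligible in mean. To see this, subtract from $u$ on each $I$ its components along the characters of order at most $R$, and apply Lemma \ref{minor} to the remainder.

Let $R_1$ be moderate and much larger than $R^m$. Apply Lemma \ref{rel} to $B$ and the products of rational characters of order at most $RR_1$ with Lipschitz approximations to the $\1_I$. The resulting $\bar B$ is a Lipschitz function of $(y_i/N_i)_i$ on each class modulo a moderate $q_1$. For any moderate $R_2$, the sum
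\[\mathcal M=\sum_{\xi\text{ of order}\le R}\ \sum_{q\le R_2}\big|H_q\big((B-\bar B)e(\xi\,\cdot)\big)\big|+\sum_{R<q\le R_2}(|H_qf|+|H_qB|)\]
has negligible mean. For the terms of the first sum with $q\le R_1$ this is Lemma \ref{rel}(2), and for all other terms it is \eqref{decay}. Let $\cG$ be the event that \eqref{gain} holds and that $\mathcal M$ and the above errors are negligible. It has probability at least $\eta/2$.

For a set $\cP$ of primes put $q_\cP=\prod_{p\in\cP}p^k$, where $k=\lceil\log_2(Rq_1)\rceil$. Let $\cP_0$ consist of the primes that divide $q_0q_1$ or are at most $Q$. Consider the sets $\cP$ obtained from $\cP_0$ by adding at most $\log_2(2R/\eta)$ primes up to $R$, and let $R_2$ exceed all the numbers $Rq_\cP$. Choose such a $\cP$, and an event $\mathcal C$ specifying $z$ and $(x,v)$ modulo $q_\cP$, so as to maximize $2^{-|\cP|}\Pr(\cG\mid\mathcal C)$. Then $|\cP\setminus\cP_0|\le\log_2(2/\eta)$. So for $q\le R$ coprime to $q_\cP$, conditioning further on $(x,v)$ modulo $q$ multiplies $\Pr(\cG\mid\mathcal C)$ by at most $2^{\om(q)}\le q$.

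For such $q$ and $b\in\Z_q^m$, let $A_qu(b)$ be the $\pi_z$-weighted sum of the means of $u$ on the sets
\[\{y\in I:\ y\in\cV+q_\cP\Z^m,\ y\equiv b\bmod q\}.\]
It depends on $V$ only through $\mathcal C$. Suppose that the conclusion fails. Then $0\le A_qf\le A_qB+\eta/10$. Up to negligible errors, $A_q\bar B$ is constant and $|A_q(B-\bar B)|\le\mathcal M$. Hence $u=f-(1+1/Q)B$ satisfies $|A_qu|\le3(A_1B+\eta)$.

The sum $H^{[q]}=\sum_{q'\mid q_\cP}H_{qq'}u$ is the average over $\cV$ of the part of $A_qu$ with frequencies of order $q$. As in \eqref{decay}, $\E(|H^{[q]}|\mid\mathcal C)\ll q^{-4}(A_1B+\eta)$. Since $q>Q$ unless $q=1$,
\[\sum_{1<q\le R}\E\big(|H^{[q]}|\,\big|\,\cG\cap\mathcal C\big)\ll Q^{-2}(A_1B+\eta).\]
On $\cG\cap\mathcal C$ we have $\sum_{q\le R}H^{[q]}\ge\eta/2$, and $H^{[1]}$ is $A_1u$ up to a negligible error. Therefore $A_1f-A_1B\ge\eta/3$, a contradiction.
\end{proof}

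\subsection{Samplers.}
We next construct random boxes on which a given polynomial loses its top degree, and on which local structure can still be detected globally.

\begin{defin}
A \emph{sampler} for $\Om$ consists of a box $\Om'$ and a random integer matrix $v$, with $V(t)=x+vt$ as before, having two properties.
\begin{enumerate}
\item[(S1)] There are $n$ \emph{principal} variables of long side $M$, whose columns form a nearly plain matrix.
\item[(S2)] Let $1\le k\le s$ and put $\|u\|_*=\E_V\sup_B|\E_{t\in\Om'}u(V(t))B(t)|$, where $B$ runs over the $1$-bounded nilsequences of degree $k$ on slices, of complexity $Q^{O(1)}$. If $|u|\le1$ and $\|u\|_*$ is substantial, then $u$ correlates substantially with some $e(P)\psi$. Here $\psi$ is a nilsequence of degree $k$, $\deg P\le s$, and every $P\circ V$ is a major polynomial plus a polynomial of degree at most $k$.
\end{enumerate}
\end{defin}

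The essential point is that the bounds in (S2) do not depend on $M$. Let $E\le\R^c$ be a rational subspace of any height, and let $T:(\Z^n)^j\to E$ be symmetric and multilinear. We call $T$ \emph{$R$-generic} on $[N]^n$ if, for every $\xi\in\Z^c\setminus E^\perp$ with $|\xi|\le R$, some coefficient of $\xi\cdot T$ is further than $R/N^j$ from $\Z$.

\begin{lemma}\label{sampler}
\begin{enumerate}
\item The plain matrix is a sampler.
\item Let $2\le j\le s$ and $c\le Q$, and let $M$ be long with $\log\log M\le Q$. There is $R=M^{Q^{O(1)}}$ such that the following holds. If $N\ge R$ and $T$ is $R$-generic, then $[N]^n$ has a sampler with $O(c+1)$ variables for which $T(vt,\dots,vt)$ is always major. The map $V$ injects $\Om'$ into $[N]^n$ outside an event of probability $O(\kappa+1/M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (2). For (1), take $w=\rho=1$ and use only Steps 3 and 5.

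\emph{1. Construction.} Put $\Lambda=E+\Z^c$ and $\T_E=\Lambda/\Z^c$. Write $\Lambda=E\oplus\bigoplus_l\Z\om_l$, where $(\om_l)$ is a reduced basis of the projection of $\Z^c$ to $E^\perp$. The lengths $|\om_l|$ are moderate, and each component of $y\in\Lambda$ is at most a moderate multiple of $|y|$. Up to a moderate factor, Haar measure on $\T_E$ lifts to $\prod_l|\om_l|$ times the product of Lebesgue and counting measure. Call $\om_l$ \emph{coarse} if $|\om_l|>M^{-3j}$, and \emph{fine} otherwise.

The variables lie in blocks $b=0,\dots,s$. Block $b$ contains six principal variables $(b,i)$. For every set $\mu$ of $j$ blocks, every coarse $l$ and every $i\le3$, give each block in $\mu$ a new \emph{auxiliary} variable of side $\lceil|\om_l|^{-1/j}\rceil$. To the monomials $\nu$ of degree $j$ attach independent random elements $y_\nu\in\Lambda$ as follows.
\begin{itemize}
\item If $\nu$ is the product of the $(b,i)$ with $b\in\mu$, then the components of $y_\nu=y_{\mu,i}$ in $E$ and in the fine groups $\Z\om_l$ are independent, and uniform subject to having length at most $M^{-j}$. The coarse components are zero.
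\item If $\nu$ is the product of the auxiliary variables for $(\mu,l,i)$, then $y_\nu=\om_l$.
\item Otherwise $y_\nu=0$.
\end{itemize}
Let the noises $\delta_\nu\in\Lambda$ be independent, with density proportional to a smooth bump on $\R^c$ of radius $M^{-Q^2}$. Let $w_\nu$ be the density of $y_\nu+\delta_\nu$ on $\T_E$, and put $w(v)=\prod_\nu w_\nu(T(v^\nu))$, where $v^\nu$ is the list of columns indexed by $\nu$.

A ball of radius $r<1$ about $0$ has measure at least $(r/2c)^{O(c)}$ in $\T_E$. Hence there is $R_1=M^{Q^{O(1)}}\ge M^{Q^2}$ such that the Fourier series of $\prod_\nu w_\nu$ has $\ell^1$ norm at most $R_1$, and such that its terms with no integer representative of size at most $R_1$ contribute at most $M^{-2}$. Let $R$ be a large constant power of $R_1$.

Start with plain principal columns, and with auxiliary columns uniform on $[N/R_1^2]^n$. In this proof $\E_v$ refers to that distribution. The sampler is obtained by weighting it with $w(v)$. The assertions that $T(vt,\dots,vt)$ is major and that $V$ is injective are immediate.

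\emph{2. Exponential sums.} A Fourier term of $w$ is $e(\sum_\nu\xi_\nu\cdot T(v^\nu))$. We regard $\xi=\sum_\nu\xi_\nu t^\nu$ as a polynomial with coefficients in the free abelian group dual to $\T_E$. Let $D=\sum_a D_a\partial_a$ be an integer derivative with $|D_a|\le M^3$. Shift each column $v_a$ by $D_az$, with $z\in[N/R_1^6]^n$, and apply Cauchy--Schwarz. This removes any bounded factor that is invariant under the shift. The terms of the new phase that are linear in $z$ are $\sum_{\nu'}(D\xi)_{\nu'}\cdot T(z,v^{\nu'})$. If $D\xi\ne0$, genericity and Weyl's inequality bound the original average by $R_1^{-2}$.

Two such steps remove any phase that is linear in the shifted columns, and they give the same bound if $DD'\xi\ne0$. Since $j\ge2$, this proves that $\E_vw=1+O(M^{-2})$ and that (S1) holds.

\emph{3. Cubes.} Suppose that $\|u\|_*$ is substantial. Put
\[\Xi(z_0,\dots,z_k)=|\Om|^{-1}\sum_x\Delta_{z_0}\cdots\Delta_{z_k}u(x),\qquad I(h)=\E_v\,w(v)\,\Xi(vh_0,\dots,vh_k),\]
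where $h_b$ is the difference of two uniform points of block $b$. Fix the variables of the blocks beyond $k$, apply (F4), and average. This shows that $\E_hI(h)$ is substantial.

For a large moderate $R_0$, we may discard a negligible set of $h$ and assume the following. The principal entries $h_{b,i}$ have size at least $M/R_0$, and their pairwise greatest common divisors are at most $R_0$. The auxiliary entries whose side exceeds $R_0$ are non-zero. Fix the principal entries so that the average of $I(h)$ stays substantial.

\emph{4. The weight on cubes.} Write $h_b=g_b\bar h_b$ with $\bar h_b$ primitive. As a function of $z_b$, the form $\Xi$ is an average of characters, of total mass at most $1$. By Step 2, a term $\xi$ therefore matters in $I(h)$ only if it omits the blocks beyond $k$, has degree at most one in each other block, and is annihilated by all $h_{a'}\partial_a-h_a\partial_{a'}$ with $a,a'$ in the same block. Such a term has the form $\sum_\mu\xi_\mu\prod_{b\in\mu}(\bar h_b\cdot t)$. Summing these terms gives, up to a negligible error,
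\[I(h)=\E_v\,\Xi(vh)\,\rho_h\big((T((v\bar h_b)_{b\in\mu}))_\mu\big).\]
Here $\mu$ runs over the $j$-subsets of $\{0,\dots,k\}$, and $\rho_h$ is the joint density of the sums $\sum_\nu\bar h^\nu(y_\nu+\delta_\nu)$, taken over the monomials with one variable from each block of $\mu$.

Put $A_{\mu,i}=\prod_{b\in\mu}h_{b,i}$ and $\bar A_{\mu,i}=\prod_{b\in\mu}\bar h_{b,i}$. Let $q$ be a moderate common multiple of all $\gcd(h_{b,1},h_{b,2})$ and $\gcd(A_{\mu,1},A_{\mu,2})$. Confine the auxiliary entries to a class modulo $q^2$ of substantial probability on which the average stays substantial, and fix $h^0$ in this class. Now the $g_b$ are constant and $\bar h\equiv\bar h^0$ modulo $q$.

We may replace $\bar h$ by $\bar h^0$ in the noise term $\sum_\nu\bar h^\nu\delta_\nu$. The change is $q$ times an element of $\Lambda$ of length at most $M^{O(1)-Q^2}$. By B\'ezout's identity it is absorbed by shifting $y_{\mu,1}$ and $y_{\mu,2}$, at a cost $M^{O(1)-Q^2}$ in total variation. The sums $\bar A_{\mu,3}y_{\mu,3}+\bar A_{\mu,4}y_{\mu,4}$ have joint density at most $M^{O(Q)}$, so $\rho_h$ changes negligibly in $L^\infty$. In the same way, shifting the principal columns replaces $v\bar h$ by $v\bar h^0$, at a cost $M^{O(Q)}R_1^{-2}$.

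Now average over the class. This replaces $\rho_h$ by the density $\rho$ of a sum of four independent terms, namely the noise and, for $i=1,2,3$,
\[Y_i=\Big(\bar A_{\mu,2i-1}\,y_{\mu,2i-1}+\bar A_{\mu,2i}\,y_{\mu,2i}+\sum_{l\text{ coarse}}\bar h^{\nu(\mu,l,i)}\om_l\Big)_\mu .\]
The components of $Y_i$ are independent. Those in $E$ have moderate density. A fine component has point probabilities at most a moderate multiple of $|\om_l|$, because its two multipliers have moderate greatest common divisor. For a coarse component, the sum of the squared point probabilities obeys the same bound, by $\sum_{a\le x}d_j(a)^2\ll x(\log 2x)^{j^2}$ and $\log M\le e^Q$. So each $Y_i$ has a density of moderate $L^2$ norm.

It follows that $\hat\rho$ has moderate $\ell^1$ norm, and that the characters at which the Fourier transform of $Y_3$ is small contribute negligibly. Thus some character $(\xi_\mu)$ has substantial mean at $Y_3$ and makes
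\begin{equation}\label{twist}
\E_v\,\Xi(z)\,e\Big(\sum_\mu\xi_\mu\cdot T(z_\mu)/g_\mu\Big),\qquad z=vh^0,\quad g_\mu=\prod_{b\in\mu}g_b,
\end{equation}
substantial.

The first property gives a moderate $q'$ such that $q'\xi_\mu$ agrees on $\Lambda$, modulo $1$, with a real linear form of moderate size. Indeed, $\xi_\mu|_E$ is moderate, and each $\xi_\mu\cdot\om_l$ is within a moderate multiple of $|\om_l|$ of a rational with moderate denominator. For coarse $l$ this is Weyl's inequality, or trivial if $|\om_l|$ is substantial. For fine $l$, the number $\xi_\mu\cdot\om_l$ is that close to fractions with denominators $\bar A_{\mu,5}$ and $\bar A_{\mu,6}$. These fractions coincide because $|\om_l|\le M^{-3j}$.

\emph{5. Conclusion.} The entries of $h_{b,1}v_{b,1}+h_{b,2}v_{b,2}$ have point probabilities at most a moderate multiple of $1/N_i$, and the same holds for the next pair of columns. So the law of $z$, viewed in cyclic groups of size comparable to the $N_i$, has a Fourier transform of moderate $\ell^1$ norm. We may therefore take $z$ uniform on a box in \eqref{twist}, at the cost of a linear phase in $z$.

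Cauchy--Schwarz in $z_0,\dots,z_k$ removes every factor that omits some $z_b$. If $j\ne k+1$, it follows that $\|u\|_{U^{k+1}}$ is substantial. If $j=k+1$, the same holds for $u\,e(-P)$, where $P(x)=\pm\xi_\mu\cdot T(x,\dots,x)/(j!\,g_\mu)$. In that case $P(vt)$ is major by the end of Step 4. Theorem A now gives (S2).
\end{proof}

\subsection{Lifting through one sampler.}

\begin{prop}\label{lift}
Let $f:\Om\to[0,1]$ and $\la\ge0$. Suppose that, with probability at least $e^{-Q}$, a sampler maps $\Om'$ into $\Om$ and $(f-\la)\circ V$ has a certificate of rank at most $c$ and complexity $Q$. Then $f-(1-1/Q)\la$ has a certificate of rank at most $c$ and complexity $Q^{O(1)}$.
\end{prop}
\begin{proof}
Necessarily $\la\le1$. Put $u=f-\la$. For $k=s,\dots,0$ we construct the following data:
\begin{itemize}
\item a polynomial sequence $g$ on $\Om$, in a group $G$ of degree at most $s$;
\item a filtered homomorphism $\pi:W\to G$ such that $\ker\pi\cap W_{k+1}$ is trivial;
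\item for a substantial set of $V$, a certificate $(S,\Phi_V,g_V)$ for $u\circ V$ on $W/\Ga_W$, of rank at most $c$, such that $g\circ V=a_V\pi(g_V)\ga_V$ on $S$, with $a_V$ slow and $\ga_V$ rational.
\end{itemize}
For $k=s$ take $G$ trivial. Suppose that the data are given for some $k\ge1$. Then $Z=\ker\pi\cap W_k$ is central. Approximate $\Phi_V$ by moderately many components with a frequency on $Z$. Call a frequency significant if its component has correlation at least $\tau$ with $u\circ V$, for a small substantial $\tau$. We may assume that the same frequencies $\xi_1,\dots,\xi_r$ form a basis among the significant ones for all $V$. Let $Z_0$ be their common kernel. Averaging over $Z_0$ changes the score negligibly. By Lemma \ref{series} we may thus assume that $\Phi_V$ is a series for a subgroup containing $Z_0$.

\emph{Global partners.} Put $\bar W=W/W_{k+1}$. The group $W$ embeds in $G\times\bar W$. After passing to sublattices, the $\xi_i$-component of $\Phi_V$ therefore extends to a Lipschitz function on $G/\Ga'\times\bar W/\bar\Ga$. We may take the extension to have frequency $\xi_i$ for the action of $Z$ on the second factor. Use a partition of unity $(\chi_e)$ on $G/\Ga'$, and freeze $a_V,\ga_V$. For each $i$, some $\big(u\cdot\chi_e(g\Ga')\big)\circ V$ then correlates substantially, on a slice, with a function $\Psi_i(\bar g_V\bar\Ga)$ of frequency $\xi_i$. This is a nilsequence of degree $k$.

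By (S2) and Lemma \ref{model}, approximate all the functions $u\cdot\chi_e(g\Ga')$ in $\|\cdot\|_*$, with negligible total error, by moderate combinations of functions $e(P)\psi$. Apart from a negligible set of $V$, each $\Psi_i(\bar g_V\bar\Ga)$ correlates on a slice with the restriction of one of these, say $e(P_i)\psi_i$. We may take the $r$ partners independent of $V$.

Adjoin the groups of the $\psi_i$ to both $G$ and $W$. For each $i$, adjoin to $G$ a line of degree $s$ carrying $P_i$. Adjoin to $W$ the same line with degree $k$, carrying $P_i\circ V$ minus its major part. This preserves all the listed properties and does not change $Z$. Now, for each $i$, some function on $\bar W/\bar\Ga$ of frequency $\xi_i$ has substantial mean along $\bar g_V$ on a slice.

\emph{Lowering $k$.} Some sides of $S$ may be too short for Lemma \ref{central}. They have moderate length, and we call the slices obtained by fixing those variables \emph{fibres}. Choose a fibre $S_0$ on which the score is substantial, and fibres $S_1,\dots,S_r$ on which the $r$ means are substantial. Let $g^{(i)}$ be the restriction of $\bar g_V$ to $S_i$. Multiply it on the left by an element of moderate size, and on the right by a lattice element, so that $g^{(i)}(0)=1$. The coefficient of $t^\nu$ in $\log g^{(i)}$ is independent of $i$ modulo $\log\bar W_{|\nu|+1}$. So $(g^{(0)},\dots,g^{(r)})$ is polynomial for the filtration
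\[D_j=\{(w_0,\dots,w_r)\in\bar W_j^{\,r+1}:\ w_i\equiv w_0\bmod\bar W_{j+1}\},\qquad j\ge1.\]
Note that $D_k$ is the diagonal copy of $\bar W_k$. Apply Lemma \ref{central} in $D_1$ with the diagonal copy of $Z$, obtaining a subgroup $L$. Project the filtration $L\cap D_j$ to the coordinate $w_0$, and lift to $W$, keeping $W_j$ for $j>k$. On $S_0$ we get $g_V=ag'\ga$, where $g'$ is polynomial for a subfiltration $W'_j\le W_j$ with $W'_k\cap Z\subs Z_0$.

Freeze $a$ and $\ga$, apply Lemma \ref{series}(1), and keep one series with substantial score. Finally divide $W'_1$ by $W'_1\cap Z_0$. This gives the data for $k-1$.

\emph{The case $k=0$.} Now $\pi$ is injective. Give the non-principal variables random values and absorb them into $x$. The score stays substantial with substantial probability. Lemma \ref{zero}(2), with $L=\pi(W)$, gives one polynomial sequence $g'$ in $L$ with $\pi(g_V)=a_V'(g'\circ V)\ga'_V$. Freeze the outer factors and apply Lemma \ref{series}(1). By a partition of unity, we may replace the kernel of the resulting series by one of moderately many fixed bumps. So there is a single $B=\Phi(g'\Ga_L)$, of rank at most $c$, such that $(uB)\circ V$ has substantial positive mean on a fixed slice with substantial probability. Normalize $B\le1$, and apply Lemma \ref{primes} to $fB$ and $(1-1/Q)\la B$.
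\end{proof}

\subsection{Proof of Theorem \ref{T4}.}
We repeatedly use the following averaging principle. Let $v$ be injective on a box, with an image of negligible diameter relative to the sides of $\Om$. Replace the $d$ factors by independent random translates of this image. With substantial probability the certificate in (a) restricts to their product with substantial score, and hypothesis (b) is inherited. In particular, we may assume that the slice of that certificate is the whole cube.

Let the certificate be given by an $H$-series and a sequence $g$. Say that it is at \emph{stage} $(k,j)$ if $G=HG_k$ and the image $P$ of $g$ in the vector group $G/HG_{k+1}$ is a major polynomial plus one of degree at most $j$. This group has dimension at most $c$. Every certificate is at stage $(1,s)$. At a stage $(s+1,j)$ the series is constant, and (b) gives the conclusion.

We reduce $(k,j)$ to $(k,j-1)$, and $(k,0)$ to $(k+1,s)$. The parameters of each reduction are chosen after those of the stage to which it leads, and $C$ is chosen last. Only the reductions with $j=1$ add to the rank, by at most $c$ each. We apply Proposition \ref{lift} with parameter at least $Q^2$, so the total loss in $\la_i$ is at most a factor $1-1/Q$.

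\emph{From cubes to boxes.} If the theorem holds at some stage for cubes, then it holds at that stage for boxes with at least one long side. Indeed, choose $M$ so that the theorem applies to cubes of side $M$ and Proposition \ref{lift} applies to its conclusion. Fix the variables of side below $M^{2n}$, sample with a plain matrix, and lift.

\emph{The case $j=0$.} By (F3), $g$ factors through the normal subgroup $HG_{k+1}$. Freezing and Lemma \ref{series}(1) give a certificate at stage $(k+1,s)$ on a product of cubic slices.

\emph{The case $j\ge2$.} Choose $M$ long compared with the bounds for boxes at stage $(k,j-1)$, and take $R$ from Lemma \ref{sampler}. Write the degree $j$ part of $P$, apart from its major part, as $T(x,\dots,x)$. Initially let $E$ be the whole space.

Suppose that some $\xi$ violates genericity. Choose a rational $w\in E$ of height $R^{O(c)}$ with $\xi\cdot w=1$. Pass to cubic slices whose step is the denominator of $w$ and whose side is smaller by a suitable factor $R^{O(c)}$. There the top-degree part of $w(\xi\cdot T)$ is integral up to a slow polynomial. So we may replace $T$ by $T-w(\xi\cdot T)$ and $E$ by $E\cap\xi^\perp$. After at most $c$ repetitions $T$ is $R$-generic.

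On the final slices, the score and the complexity of the certificate are bounded independently of $M$ and $R$. Sample by Lemma \ref{sampler}(2), apply the result for boxes at stage $(k,j-1)$, and lift by Proposition \ref{lift}. A certificate on a slice is a certificate on $\Om$, and here the slice has complexity $Q^{O(1)}\log R\le Q^C$.

\emph{The case $j=1$.} Let $\al x\in\R^{c_1}$ be the linear part of $P$, where $c_1\le c$, and let $\Om=[N]^n$. Choose a reduced basis $(w_l)$ of the lattice $\{(x/N,\al x-b):x\in\Z^n,\ b\in\Z^{c_1}\}$. Let $v$ be the matrix of the corresponding vectors $x$, and put $N_l=\lceil\kappa/|w_l|\rceil$ for a small substantial $\kappa$. On $\prod_l[N_l]$ the map $v$ is injective, its image has substantial density and negligible diameter, and $\al vt$ is major. The result for boxes at stage $(k,0)$ gives a certificate for some $u=f_i-\la_i'$ on a translate of this progression. We must turn it into a certificate on $\Om$.

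The coordinates $t_l$ are integer affine functions of $(x,b)$, and $t_l/N_l$ is a moderately Lipschitz function of $(x/N,\al x-b)$. Smooth the boundary of the slice, fix the residue class of $(x,b)$, and localize $x/N$. We find that on some slice of $\Om$, in rescaled coordinates, $u$ has substantial positive correlation with
\begin{equation}\label{bracket}
\sum_{b\in\Z^{c_1}}\chi(b-\al x-\al_0)\,\Phi(g(x,b)\Ga).
\end{equation}
Here $\chi\ge0$ is a Lipschitz bump, and $\Phi$, $H$, $g$ now denote the data of the new certificate.

Following an idea of Manners \cite{Ma}, let $P_i$ be the group of polynomial maps $\R^{c_1}\to G$ whose logarithm has its degree $e$ coefficients in $\log G_{e+i}$. The group $\tilde G=P_0\rtimes\R^{c_1}$ acts transitively on $\R^{c_1}\times G/H$ by $(p,y)(z,aH)=(z+y,p(z)aH)$. Its lattice consists of the $(p,y)$ with $p(\Z^{c_1})\subs\Ga$ and $y\in\Z^{c_1}$. So \eqref{bracket} is the series with kernel $\chi\otimes\phi$, of rank $c_1+\dim G/H$, evaluated at $\tilde g(x)=(g(x,\cdot),-\al x-\al_0)$.

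The normal subgroups $P_1\rtimes\R^{c_1},P_2,\dots,P_s$ form a filtration of degree $s$. The sequence $\tilde g(0)^{-1}\tilde g(x)$ is polynomial for it, because $g(0,z-\al x)^{-1}g(x,z)$ is polynomial in $(x,z)$ and trivial at $x=0$. Write $\tilde g(0)$ as an element of moderate size times a lattice element, and conjugate the sequence by the latter. Lemma \ref{series}(1), with $L=P_1\rtimes\R^{c_1}$, gives the required certificate. \qed

\subsection{Passing to progressions.}

\begin{thmC}[\cite{Sch}; see also {\cite[Section 2]{LSS2}}]
For $\al\in\R^c$ and $j\ge1$ there is an integer $1\le r\le N$ with $\|r^j\al\|_\infty\ll_j cN^{-b_j/c^2}$, where $b_j>0$ depends only on $j$.
\end{thmC}

\begin{lemma}\label{schmidt}
There is $C$ with the following property. Let $\Om=[N]^n$, suppose that hypothesis \emph{(a)} of Theorem \ref{T4} holds, and suppose that $N_1=N^{(c+2)^{-C}}$ is at least $\exp(Q^C)$. Then $U$ has positive mean on a product sub-cube of side at least $N_1$.
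\end{lemma}
\begin{proof}
Restrict to parallel lines and run through the same stages. At a stage with $j\ge1$, apply Theorem C to the degree $j$ coefficient, with $r$ at most the square root of the current length. On suitably short progressions of step $r$, the certificate is at stage $(k,j-1)$. Each of the $O(1)$ reductions divides the logarithm of the length by $(c+2)^{O(1)}$. At the end $U$ has substantial positive mean on a product of progressions. Trim their common length to an $n$th power $M^n$, and identify $[M^n]$ with $[M]^n$ by expansion in base $M$.
\end{proof}

\section{Shift comparison and the counting lemma}

In this section $\eps>0$ is fixed, $M$ is long, and all variables range over $\Z_M^n$. A \emph{test} of degree $k$ is a $[0,1]$-valued nilsequence of degree $k$ on $[M]^n$. Tests of degree $0$ are constants. Indicators of slices, and of the Bohr sets below, agree with tests of degree $1$ up to a negligible $L^1$ error. The following lemma is proved in the appendix.

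\begin{lemma}\label{KM}
On a finite abelian group let $-1\le u\le1$ and $0\le J,b\le1$. Suppose that $\E_{x,h}u(x)J(x+h)b(h)\ge e^{-Q}$. Then $u+\eps|u|$ has substantial positive mean on a translate of a regular Bohr set of rank $Q^{O(1)}$ and substantial radius.
\end{lemma}

\begin{lemma}[Shift comparison]\label{shift}
Let $1\le k\le s$, $-1\le u\le1$ and $0\le J\le1$. Let the $B_h$ be tests of degree $k-1$ and complexity $Q$. If $\E_{x,h}u(x)J(x+h)B_h(x)\ge e^{-Q}$, then $u+\eps|u|$ has substantial positive correlation with a test of degree $k$.
\end{lemma}
\begin{proof}
For $k=1$ this is Lemma \ref{KM}. Otherwise regard $x,h$ as points of $[M]^n$, and extend $J$ periodically to $[2M]^n$. By the Gowers--Cauchy--Schwarz inequality, if $\E_h\|u\,J(\cdot+h)\|_{U^k}$ is substantial then so are $\|u\|_{U^{k+1}}$ and $\|J\|_{U^{k+1}}$. Hence (F4), Theorem A and Lemma \ref{model} let us replace first $u$, and then $J$, by moderate combinations of nilsequences $\psi_i$ and $\psi_j'$ of degree $k$. The error is negligible for every family $(B_h)$ of degree $k-1$ and complexity $Q$.

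For each $h$ apply Lemma \ref{rel} to $B_h$ and the products $\psi_i(x)\psi'_j(x+h)$. By (2) we may replace $B_h$ by $\bar B_h$, and by (1) we may then return to $u$ and $J$. Keep a substantial set of $h$ with substantial positive contribution for which the chosen products, sublattices and moduli agree.

By (3), up to a negligible error, $\bar B_h(x)$ is a non-negative combination of moderately many functions $\1_S(x)\chi(x)\chi'(x+h)$. Here $S$ is a slice, $\chi$ and $\chi'$ are tests of degree $k$, and only the coefficients depend on $h$. So
\[\E_{x,h}(u\1_S\chi)(x)\,(J\chi')(x+h)\,b(h)\]
is substantial and positive for one such function and some $0\le b\le1$. Apply Lemma \ref{KM} in $\Z_{3M}^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Suppose that $-1\le u\le1$, that $J_\om$ and $b$ take values in $[0,1]$, and that
\begin{equation}\label{cube}
\E_{x,h_1,\dots,h_k}\,u(x)\,b(h)\prod_{\om\in\{0,1\}^k\setminus\{0\}}J_\om(x+\om\cdot h)
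\end{equation}
is substantial and positive. Then $u+O(\eps)|u|$ has substantial positive correlation with a test of degree $k$. This follows by induction: fix $h_1$, apply the case $k-1$ to $u(x)J_{(1,0,\dots,0)}(x+h_1)$, and then use Lemma \ref{shift}.

Let $q$ be an even integer with $Q/\eps\le q\ll Q$. For $\mathcal E\subs[q]^{s+1}$ we claim that
\begin{equation}\label{grid}
\E\prod_{(a_0,\dots,a_s)\in\mathcal E}\nu(x_{0,a_0}+\dots+x_{s,a_s})\le2(1+O(\eps))^{|\mathcal E|}.
\end{equation}
Single out one factor and fix all variables not occurring in it. Let $x$ be its argument, and put $h_i=-x_{i,a_i}$ for $i\ge1$. The remaining factors then have the shape of those in \eqref{cube}, up to a moderate constant. By hypothesis we can therefore replace the chosen factor by $1+O(\eps)$, with a negligible additive loss in the upper bound. Repeating this proves \eqref{grid}.

We now induct on $t$, the cases $t\le1$ being trivial. Let $y=(x,r,r')$ and $\psi_i(y)=x+l_i(r,r')$. For $a,b\in\{0,1\}$ put
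\[\Lambda_{ab}=\E\,\rho\,\nu(\psi_1)^a\nu(\psi_2)^b\prod_{i\ge3}\nu(\psi_i).\]
Let $(O_{ab})$ be an orthogonal matrix, and put $\Theta=\sum_{a,b}O_{ab}\nu(\psi_1)^a\nu(\psi_2)^b$.

The direction $e_2=(1,0,0)$ fixes $\rho$ and moves every $\psi_i$. For $i\ge3$ choose an integer direction $e_i$ that fixes $\psi_i$ and moves all the other forms. Apply H\"older's inequality with exponent $q$ along $e_2,\dots,e_t$ in turn. The first step removes $\rho$. The step along $e_i$ removes a product of $q^{i-2}$ copies of $\nu(\psi_i)$. This product is bounded by $\exp(Qq^{i-2})$, and its mean is controlled by \eqref{grid}. Each step thus costs a factor $1+O(\eps)$ after taking roots, and
\[\Big|\sum_{a,b}O_{ab}\Lambda_{ab}\Big|\le(1+O(\eps))\Big(\E_{y,z}\prod_{a_2,\dots,a_t\le q}\Theta\big(y+\textstyle\sum_i z_{i,a_i}e_i\big)\Big)^{1/q^{t-1}}.\]
The values $\psi_1(y)$ and $\psi_2(y)$ are independent, and tensor powers of $(O_{ab})$ are orthogonal. By Cauchy--Schwarz, the last average is at most the geometric mean, over $j=1,2$, of
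\[\E_{x,x',z}\prod_a\big(1+\nu(x+z_a^{(j)})\nu(x'+z_a^{(j)})\big),\qquad z_a^{(j)}=\sum_i\psi_j(e_i)z_{i,a_i}.\]
Expanding and using \eqref{grid}, we obtain $|\sum O_{ab}\Lambda_{ab}|\le2+O(\eps)$.

So the singular values of $(\Lambda_{ab})$ have sum at most $2+O(\eps)$. Its entries other than $\Lambda_{11}$ are $1+O(\eps^{2^{1-t}})$. For the matrix with entries $1,1,1,\la$, the sum of the singular values is $1+\la$ if $\la\ge1$, and $\sqrt{4+(1-\la)^2}$ otherwise. Hence $\Lambda_{11}=1+O(\eps^{2^{-t}})$.
\end{proof}

\section{Proof of the main results}

Fix $\ell$ and put $s=2\ell$. Grids in $(\Z^n)^d$ are defined as before, with $r\in\Z^n\setminus\{0\}$. An \emph{obstruction} on a cube consists of subsets $X_1,\dots,X_d$ of the cube and a function $\vp:\prod_iX_i\to[-1,1]$ whose mean on every $\ell$-grid in $\prod_i X_i$ is at most $0$. Its \emph{margin} is the mean of $\vp$. Write $\al_i$ for the density of $X_i$, and call $\mu=\prod_i\al_i$ its \emph{size}. Obstructions restrict to subsets of the $X_i$ and to product sub-cubes.

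Let $\cR(L,c,Q;\si,p)$ denote the following statement.

\smallskip
\emph{For every obstruction of margin at least $\si$ and size at least $e^{-p}$ on a cube of side at least $e^Q$, some $\1_{X_i}-L\al_i$ has a certificate of rank at most $c$ and complexity $Q$.}

\subsection{A constant gain.}

\begin{lemma}\label{base}
For fixed $\si\in(0,1]$ and $L\ge1$ there is $C$ such that $\cR(L,p^C,p^C;\si,p)$ holds for all large $p$.
\end{lemma}
\begin{proof}
The rank of a certificate is at most its complexity, so we ignore it. We induct on $d$. Let $\eps$ be small in terms of $\si$ and $\ell$, and put $Y=X_2\times\dots\times X_d$.

\emph{Step 1.} Consider an obstruction of size $e^{-O(p)}$ on a cube $[M]^n$, with $\log M$ at least a large power of $p$. Let $w:[M]^n\to[0,1]$ have mean $e^{-O(p)}$ and be supported on points $x\in X_1$ with $\E_{y\in Y}\vp(x,y)\ge\si/2$. We claim that, for any fixed $L'$, one of the functions
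\[w-(1+\eps)\E w,\qquad \1_{X_i}-L'\al_i\quad(i\ge2)\]
has a certificate of complexity $p^{O(1)}$.

Suppose that the first does not. Put $\kappa=e^{-p^2}$, and set $w$ equal to zero within $2n\kappa M$ of the boundary. Delete $O(1)$ layers, so that Proposition \ref{count} applies, with $2\eps$ in place of $\eps$ and with $Q$ a large power of $p$. Let $\nu=w/\E w$. Expanding the square gives, for each $a_0\in[\ell]$ and each probability density $\rho\le e^{Q/2}$,
\[\E_x\,\nu(x)\Big(\E_r\,\rho(r)\prod_{a\in[\ell]\setminus\{a_0\}}\nu(x+(a-a_0)r)-1\Big)^2\ll\eps^{2^{-s}}.\]
Put $\vp'(y)=\E_x\nu(x)\vp(x,y)$. Call a pair $(y,r)$ \emph{bad} if
\[\E_x\Big(\prod_{a\in[\ell]}\nu(x+ar)\Big)\,\E_{a\in[\ell]}\,\vp(x+ar,y)<\vp'(y)-\si/8.\]
For each $y$, the bad $r$ have density at most $e^{-Q/2}$. Otherwise we could take $\rho$ uniform on them and apply Cauchy--Schwarz. Note that progressions in the support of $\nu$ with $\|r\|_\infty\le n\kappa M$ do not wrap around.

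If $d=1$, any such non-zero $r$ that is not bad yields a grid of positive mean, a contradiction.

If $d\ge2$, sample a product sub-cube of side $M_0$ in the last $d-1$ factors, using a plain matrix $v$. Here $\log M_0$ is a large power of $p$, chosen before $Q$. For $t\ne0$ the vector $vt$ has density at most $(2M_0/\kappa)^n$ on $\Z_M^n$. So with probability at least $1-e^{-Q/4}$, no point $y\in Y$ of the sub-cube forms a bad pair with a non-zero difference $vt$. In that case $(\vp'-\si/8)/2$ is an obstruction on the sub-cube, since a grid on which it has positive mean would extend to a grid on which $\vp$ has positive mean.

Let $\mu'=\prod_{i\ge2}\al_i$. With probability $\gg\mu'$, the function $(\vp'-\si/4)\1_Y$ has mean at least $\si\mu'/8$ on the sub-cube. The new obstruction then has margin at least $\si/16$ and size $\gg\mu'$. Either some $X_i$ has density at least $3L'\al_i$ there, or every $X_i$ has density $\gg\al_i$ and we use the induction hypothesis with a large constant gain. In both cases some $\1_{X_i}-2L'\al_i$ has a certificate on the sub-cube. Proposition \ref{lift} proves the claim.

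\emph{Step 2.} Now take an obstruction as in the statement, and put $\mu_j=(1+\eps)^j\si\mu/2$. Let $T=O(1)$ satisfy $\mu_T\ge(3L)^d\mu$. We prove the following by downward induction on $j\le T$. Let $X_1'\subs X_1$, and suppose that $(\vp-\si/2)\1_{X_1'\times Y}$ has mean at least $\mu_j$ on a product sub-cube of side at least $\exp(p^{C_j})$. Then some $\1_{X_i}-2^{j/T}L\al_i$ has a certificate there of complexity $p^{C_j}$.

This is trivial if some $X_i$ has density at least $3L\al_i$ on the sub-cube, as must happen for $j=T$. Otherwise every $X_i$ has density $\gg\al_i$ there. Apply Step 1 on the sub-cube, with $w$ the positive part of the first marginal and with $L'$ large. If the certificate is for one of the sets, we are done. If it is for $w-(1+\eps)\E w$, let $X_1''$ be the support of $w$. Then
\[U=(\vp-\si/2)\1_{X_1''\times Y}-\mu_{j+1}\]
satisfies hypothesis (a) of Theorem \ref{T4}, and the case $j+1$ is hypothesis (b). This completes the induction, and the case $j=0$ is the lemma.
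\end{proof}

\subsection{Squaring the gain.}
An increment for one of the sets is useful only if the margin survives it. We arrange this by pruning beforehand.

\begin{lemma}\label{prune}
Assume $\cR(L,c,Q;\si,p)$ with $Q\ge p$. Consider an obstruction of margin at least $\si+\beta$ and size $\mu\ge2e^{-p}/\beta$, on a cube of side at least $e^Q$. There are subsets $X_i'\subs X_i$ such that a marginal of
\[U=(\vp-\si)\1_{X_1'\times\dots\times X_d'}-L'\mu,\qquad L'=L\beta^2/4d,\]
has a certificate of rank at most $c$ and complexity $O(Q)$. On every product sub-cube where $U$ has positive mean, the $X_i'$ form an obstruction of margin at least $\si$ and size at least $L'\mu$.
\end{lemma}
\begin{proof}
Repeatedly delete any point of any $X_i$ at which the $i$th marginal of $(\vp-\si)\1_{\prod_jX_j'}$ is below $\beta\mu/(2d\al_i)$. The total loss in the mean is at most $\beta\mu/2$, so the final mean is at least $\beta\mu/2$. The remaining obstruction has margin at least $\si$ and size at least $\beta\mu/2$. In particular its densities satisfy $\al_i'\ge\beta\al_i/2$.

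Some $\1_{X_i'}-L\al_i'$ therefore has a certificate. The $i$th marginal of $U$ is at least $\beta\mu/(2d\al_i)$ times this function. The last assertion holds because $\vp-\si\le1$.
\end{proof}

\begin{lemma}\label{square}
Assume $\cR(L,c,Q;\si,p)$, where $Q\ge p$ is large, $0<\beta\le1$ and $L\ge(8d/\beta^2)^2$. Then, with $C=C(d,s)$,
\[\cR\big(L^2,\,4dsc,\,Q^C;\ \si+4d\beta,\,p-\log(2/\beta)\big)\]
holds.
\end{lemma}
\begin{proof}
We prove the following for $j=0,\dots,4d$. Consider an obstruction of margin at least $\si+j\beta$ and size $\mu\ge2e^{-p}/\beta$, on a cube of side at least $\exp(Q^{C_j})$. Let $\la_i\ge0$ satisfy $\prod_i(2\la_i)\le(L')^j\mu$. Then some $\1_{X_i}-(1-1/Q)^j\la_i$ has a certificate of rank at most $jsc$ and complexity $Q^{C_j}$.

For $j=0$ some $\al_i\ge2\la_i$, and a constant serves as the certificate. To pass from $j$ to $j+1$, apply Lemma \ref{prune} with $\si+j\beta$ in place of $\si$. This gives hypothesis (a) of Theorem \ref{T4}. The case $j$, applied to the sets $X_i'\subs X_i$, gives hypothesis (b).

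Since $L'\ge2L^{1/2}$, we may take $\la_i=2L^2\al_i$ when $j=4d$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}.}
Let $p$ be large. By Lemma \ref{base}, $\cR(L_0,p^{O(1)},p^{O(1)};\si/4,2p)$ holds, where $L_0\ge e$ is a sufficiently large constant. Apply Lemma \ref{square} repeatedly, with $\beta=2^{-j}\si/(16d)$ at the $j$th step. Stop after $\lceil\tau\log_2p\rceil$ steps. If $\tau\in(0,1/2)$ is small in terms of $d$ and $s$, we obtain
\begin{equation}\label{final}
\cR\big(\exp(p^\tau),\ p^{O(1)},\ \exp(p^{1/2});\ \si/2,\ 3p/2\big).
\end{equation}

Suppose that a cube of side $M$, with $\log\log M\ge p^{1-\tau/2}$, carries an obstruction of margin at least $\si$ and size at least $e^{-p}$. Apply Lemma \ref{prune} with \eqref{final} and $\beta=\si/p$, and then Lemma \ref{schmidt}. This multiplies the size by at least $\exp(p^\tau/2)$, lowers the margin by at most $\si/p$, and lowers $\log\log M$ by $O(\log p)$.

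Repeat this step $\lceil3p^{1-\tau}\rceil$ times. Throughout, the margin stays above $3\si/4$, and $\log\log M$ stays above $\frac12p^{1-\tau/2}$, which is much larger than $p^{1/2}$. So both lemmas continue to apply. But the final size exceeds $1$, a contradiction.

Finally, let $M=\lceil N^{1/n}\rceil$ and identify $[M^n]$ with $[M]^n$ by expansion in base $M$. A counterexample to Theorem \ref{T3} gives an obstruction of size at least $e^{-p}$, where $p=2d(\log\log N)^{1+\theta}$. If $\theta=\tau/2$ and $N$ is large, then $\log\log M\ge p^{1-\tau/2}$. This proves Theorem \ref{T3}, and with it Theorems \ref{T1} and \ref{T2}. \qed

\appendix
\section{Shift comparison in degree one}

We prove Lemma \ref{KM} by the unbalancing and sifting method of Kelley and Meka \cite{KM}, in the Bohr set form of Bloom and Sisask \cite{BS}. Recall that every Bohr set has a regular dilate by a factor in $[1/2,1]$. If $B$ is regular of rank $r$, then translation by an element of its $\kappa$-dilate changes the uniform measure on $B$ by $O(r\kappa)$ in total variation. We use the following special case of \cite[Theorem 5.4]{SS}; see also \cite{BS}.

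\begin{thmD}
Fix $\eps>0$. Let $B_1,B_2$ be regular Bohr sets of rank $r$, and let $K\ge2$. Let $A_1\subs B_1$ and $A_2\subs z+B_2$ have relative densities at least $e^{-K}$, and let $|S|\le2|B_1|$. There is a regular Bohr set $B^*\subs B_2$ of rank $r+K^{O(1)}$, with radius at least $e^{-O(K)}(r+1)^{-O(1)}$ times that of $B_2$, such that
\[\Pr_{a_1\in A_1,\,a_2\in A_2}(a_1-a_2+t\in S)\]
varies by at most $\eps$ as $t$ ranges over $B^*+B^*$.
\end{thmD}

\begin{proof}[Proof of Lemma \ref{KM}]
Let $\eps_2=\min(\eps,1)/10$, and let $\eps_1$ be small in terms of $\eps_2$. Put $\kappa=e^{-CQ}$ with $C$ large. For a regular Bohr set $B$, let $B'$ be a regular dilate by a factor in $[\kappa/2,\kappa]$. Let $\Pi(B)$ be the maximum of $\Sigma/(\al\beta)^{1/3}$, where
\[\Sigma=\E_{x\in B',\,h\in B}\,u(x_0+x)\1_J(x+h)\1_b(h),\]
$x_0$ is arbitrary, and $J,b$ are now non-empty subsets of $B$ with densities $\al,\beta$. Then $\Pi(B)\le1$. For the whole group, $\Pi\ge e^{-Q}$.

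A \emph{refinement} of $B$ is a regular Bohr set $B^*\subs B'''$ that obeys the rank and radius bounds of Theorem D, with $B_2=B'''$ and $K=Q^3$. Pass to a refinement as long as this multiplies $\Pi$ by at least $1+\eps_1$. The process stops after $O(Q)$ steps, at a Bohr set $B$ of rank $Q^{O(1)}$ and substantial radius. Fix optimal $x_0,J,b$. Since $\Sigma\le(\al\beta)^{1/2}$, we have $\al\beta\ge e^{-6Q}$ and $\Sigma\ge e^{-3Q}$. Errors from regularity are therefore negligible, and we omit them.

\emph{Local densities.} Comparing $J$ with $J\setminus J_1$ shows that every $J_1\subs J$ contributes at least $\Sigma|J_1|/(3|J|)$ to $\Sigma$. The same holds for subsets of $b$. Let $B^*$ be a refinement, and let $\al X(y)$ and $\beta Y(y)$ be the densities of $J$ and $b$ on $y+B^*$. Let $L$ be the largest value of $X$ or $Y$. Restrict the relevant set to a translate where $L$ is attained, and average $x$ over translates of $(B^*)'$. This gives $L/3\le(1+\eps_1)L^{2/3}$, so $L\ll1$.

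Averaging over all translates instead gives
\[\E_{x\in B',\,h\in B}\,(X(x+h)Y(h))^{1/3}\ge1-2\eps_1.\]
Both $X$ and $Y$ have mean $1$, so H\"older's inequality gives $\E_{B}(\sqrt X-1)^2\ll\eps_1$. As $X$ is bounded,
\begin{equation}\label{energy}
|B|^{-1}\sum_yX(y)^2\le1+O(\eps_1),
\end{equation}
and likewise for $Y$.

\emph{Unbalancing and sifting.} Let $q$ be an even integer close to $10Q$. For $t,t'\in B''$ put
\[k(t,t')=\E_{h\in B}\,(\1_J/\al-1)(h+t)\,(\1_J/\al-1)(h+t').\]
We claim that $\|k\|_q\le\eps_2$. Suppose not. All moments of $k$ are non-negative. So for an even $q'$ equal to a large constant multiple of $q$,
\[\E(1+k)^{q'}\ge\sum_{i\ge q\text{ even}}\binom{q'}{i}\eps_2^i\ge\tfrac14(1+\eps_2)^{q'}.\]
Here $1+k(t,t')=D(t-t')$, where $D(z)=\al^{-2}\E_{h\in B}\1_J(h)\1_J(h+z)$. By averaging, there is a translate $z+B'''$ such that the mean of $D(t-t')^{q'}$ over $t\in B''$ and $t'\in z+B'''$ is at least $(1+0.9\eps_2)^{q'}$. Let $S$ be the set of these differences $t-t'$ at which $D\ge1+\eps_2/2$. Then $|S|\le2|B''|$.

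Choose $h_1,\dots,h_{q'}\in B$ at random, and intersect $B''$ and $z+B'''$ with all the sets $J-h_i$. Call the results $A_1$ and $A_2$. A pair $(t,t')$ survives with probability $(\al^2D(t-t'))^{q'}$. So for some choice both sets have relative density $e^{-O(Q^2)}$, and a proportion $1-o(1)$ of their differences lies in $S$. Theorem D gives a refinement $B^*$ such that the average of $D(z'+t_1+t_2)$ over $t_1,t_2\in B^*$ exceeds $1+\eps_2/4$ for some $z'$. By Cauchy--Schwarz this contradicts \eqref{energy}. The claim follows, and so does its analogue for $b$.

\emph{Conclusion.} Write $\E_{h\in B}\1_J(x+h)\1_b(h)=\al\beta(1+c(x))$. For $x\in B'$ and $t,t'\in B''$,
\[c(x+t-t')=\E_{h\in B}\,(\1_J/\al-1)(h+x+t)\,(\1_b/\beta-1)(h+t').\]
Expand the $q$th power and apply Cauchy--Schwarz. By the two claims, the $L^q$ norm in $(t,t')$ is at most $2\eps_2$. So $|c|\le4\eps_2$ on all but a proportion $2^{-q}$ of $B'$. Therefore
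\[\Sigma\le\al\beta\,\E_{x\in B'}(u+\eps|u|)(x_0+x)+\Sigma/2,\]
which proves the lemma.
\end{proof}

\end{document}
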